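# A rate of convergence for the critical planar Ising magnetization field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical Ising magnetization field on $a\mathbb Z^2$ is known to converge as $a\to0$. We prove that its integral against a test function converges at rate $a^{7/4-\varepsilon}$, for every $\varepsilon>0$, in every Wasserstein distance $W_p$ and in Kolmogorov distance. We also identify the term of order $a^{7/4}$ in the variance.

## 1. Introduction

Let $(\sigma_x)_{x\in\mathbb Z^2}$ be the critical infinite-volume Ising model. Write $\sigma_V=\prod_{x\in V}\sigma_x$ and $\tau(x)=\langle\sigma_0\sigma_x\rangle$. Let $[y]$ denote the coordinatewise rounding of $y\in\mathbb R^2$, either always down or always to the nearest integer. Fix an integer $m\ge1$ and put
$$X_a=X_a(f)=a^{-1/8}\int f(y)\,\sigma_{m[y/a]}\,dy=a^{15/8}\sum_x f_a(x)\,\sigma_{mx},$$
where $f_a(x)$ is the average of $f$ over the cell $\{y:[y/a]=x\}$. The case $m=1$ is the usual magnetization field. Larger $m$ gives the magnetization of a sublattice.

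### Previous results

Following Camia and Newman [CN], Camia [C, Theorem 1] proved that the smeared field has subsequential limits in $W_2$. Camia, Garban and Newman [CGN1] proved that the limit is unique and conformally covariant, using the convergence of spin correlations due to Chelkak, Hongler and Izyurov [CHI]. They studied its tails and density in [CGN2]. Furlan and Mourrat [FM] proved tightness in Besov spaces of every index below $-1/8$. Geometric representations of the limit appear in [CCK, AHL, CGS].

To my knowledge, no rate of convergence is known for the law of the critical magnetization. The nearest quantitative results concern other objects: the two-point function [AP], interfaces [BR], and the Gaussian regime $\beta<\beta_c$ [GP].

### New results

Let $\operatorname{osc}_bf(y)$ be the oscillation of $f$ on the ball $B(y,b)$. Call $f$ *admissible* if it is bounded, Borel, compactly supported and not a.e. zero, and
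$$\|\operatorname{osc}_bf\|_{L^{16/15}}\le Cb^{7/8}\qquad(0<b\le1).$$
Examples are compactly supported $\frac78$-Hölder functions and indicators of bounded Lipschitz domains. Let $X_0$ denote the limit in law of $X_a$.

**Theorem 1.** *Let $f$ be admissible, $\varepsilon>0$, $B<\infty$ and $1\le p<\infty$. There is $C$ such that for every $a\in(0,1]$ one can couple $X_a$ and $X_0$ with*
$$P\big(|X_a-X_0|>a^{7/4-\varepsilon}\big)\le Ca^B .$$
*Moreover,*
$$W_p(X_a,X_0)+\sup_x|P(X_a\le x)-P(X_0\le x)|\le Ca^{7/4-\varepsilon}.$$

**Theorem 2.** *There are constants $\kappa_m=1+O(m^{-1/4})$ such that for admissible $f$,*
$$EX_a^2=EX_0^2+\big(\kappa_m\|f\|_2^2+o(1)\big)a^{7/4}.$$
*Whenever $\kappa_m\ne0$, in particular for all large $m$, we have $W_p(X_a,X_0)=a^{7/4+o(1)}$ for every $p\ge2$.*

**Corollary.** *The distance bounds of Theorem 1 hold for $a^{15/8}\sum_xf(ax)\sigma_x$ with $0\neq f\in C_c^2$. They also hold for the variance-one block magnetization $M^a$ of [C].*

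So the exponent in Theorem 1, as stated for all $m$, cannot be improved. For $m=1$ alone I do not prove optimality. The constant $\kappa_1$ is a regularized sum of $\tau$, whose numerical value is about $-0.104$ (see [KAP]), but I have no proof that $\kappa_1\neq0$. Without using that value, the exponent for the block magnetization lies in $[7/4,15/8]$, because $M^a$ lives on a lattice of span $\asymp a^{15/8}$ and its limit has a density.

### Method

We keep only every $M$-th spin in each direction, where $M=a^{-\theta}$, with a uniformly random shift. This is a martingale perturbation of size about $a^{7/8}$, so it changes the Laplace transform by about $a^{7/4}$.

The remaining spins are far apart. We show that their correlations are polynomials in $M^{-2}$ to any polynomial accuracy, for up to $\log^2(1/a)$ spins. Richardson extrapolation in $M$ then gives the rate.

Computing ratios of correlations from a fermionic observable is the strategy of [CHI]. Branching kernels built from discrete exponentials, and the Cauchy formula for spinors, come from Dubédat [D] and Chelkak, Izyurov and Mahfouf [CIM]. Here we extend that analysis to all orders, with polynomial dependence on the number of spins.

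## 2. Preliminaries

Constants $c,C$ may depend on $f$, $m$ and other fixed parameters. We use the Griffiths and FKG inequalities, the Edwards–Sokal coupling, and four published facts.

**(F1)** (The RSW estimates of [DHN] and their standard consequences.) We have $\tau(x)\asymp(1+|x|)^{-1/4}$. Under plus boundary conditions, a spin at distance $R$ from the boundary has mean at most $CR^{-1/8}$. In a free box of side $R$, spins in the middle half have correlation at least $cR^{-1/4}$. In a wired box, the boundary FK cluster misses the middle half with probability at least $c$.

**(F2)** (FKG and [DSS, Corollary 1.3].) Under any boundary spins and any external field, $0\le\operatorname{Cov}(\sigma_x,\sigma_y)\le\tau(x-y)$.

**(F3)** (Gaussian domination [FSS].) For finitely supported real weights $j_e$ on edges,
$$E\exp\sum_ej_e(\sigma_{e^+}-\sigma_{e^-})\le\exp\Big(C\sum_e j_e^2\Big).$$

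**(F4)** ([CGN1].) For $m=1$ and $f\in C_c^\infty$, the variable $X_a(f)$ converges in law.

By (F1), (F2) and the Hardy–Littlewood–Sobolev inequality, under any external field,
$$\operatorname{Var}X_a(\varphi)\le C\iint\frac{|\varphi(y)\varphi(y')|}{|y-y'|^{1/4}}\,dy\,dy'\le C\|\varphi\|_{16/15}^2. \tag{1}$$
Hence $Ee^{hX_a(\varphi)}\le\exp(Ch^2\|\varphi\|^2_{16/15})$, and (F4) extends to admissible $f$. It also extends to $m>1$. Indeed, the asymptotics (9) below and dominated convergence show that $X_a$ differs by $o(1)$ in $L^2$ from $m^{-1/8}$ times the $m=1$ variable of mesh $a/m$.

Put $Z_a(z)=Ee^{zX_a}$ for $a\ge0$. Then $Z_a\to Z_0$ locally uniformly, and on the real line
$$Z_a\ge1,\qquad0\le(\log Z_a)''\le C. \tag{2}$$

An admissible $f$ is continuous a.e. Replacing $f$ by $-f$ if necessary, we fix a *good square* on which $f\ge c>0$.

**Lemma 3.** *Let $Q$ be a box of side $R\ge R_0$ with arbitrary boundary spins, and let $S=R^{-15/8}\sum_{x\in Q\cap m\mathbb Z^2}w_x\sigma_x$ with $|w_x|\le C$. Then $Ee^{hS}\le e^{C(|h|+h^2)}$. If all $w_x\ge c$, then $\operatorname{Var}S\ge c'$.*

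*Proof.* (F1) gives $|ES|\le C$, and (F2) bounds the second derivative of $\log Ee^{hS}$.

The associated FK measure is the wired measure conditioned on a decreasing event, namely that opposite boundary spins are not connected. So with probability at least $c$ the boundary clusters miss the middle half of $Q$. Given these clusters, the other spins form an Ising model with free boundary conditions. On this event the conditional variance of $S$ is bounded below, by Griffiths' inequality and (F1). ∎

The next lemma is a version of estimates in [CGN2].

**Lemma 4.** *For $0\le a\le1$ and real $h,t$:*

1. $Z_a(h)\le\exp(C+C|h|^{16/15})$.
2. $|Z_a(h+it)|\le\exp(C+C|h|^{16/15}-c|t|^{16/15})$ *if* $|t|\le ca^{-15/8}$.
3. $Z_0(h)\ge\exp(c|h|^{16/15}-C)$.

*Proof.* A box of side $R$ contributes $(aR)^{15/8}S$ to $X_a$. Non-adjacent boxes are independent given the spins outside them. We work with $a>0$ and pass to the limit for $a=0$.

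(1) If $|h|\ge ca^{-15/8}$, use $|X_a|\le Ca^{-1/8}$. Otherwise we may assume $|h|\ge1$. Tile the support by $O(|h|^{16/15})$ boxes with $|h|(aR)^{15/8}\asymp1$. Split them into four classes of non-adjacent boxes, and apply Hölder's inequality and Lemma 3. The constants depend only on bounds for $|f|$ and its support.

(2) By part 1, we may assume that $|t|$ is large and $|h|/|t|$ is small. Take $c|t|^{16/15}$ non-adjacent boxes in the good square, with $|t|(aR)^{15/8}\in[t_0/2,t_0]$ for a small constant $t_0$. By Lemma 3 and Taylor's formula, the conditional factor from each box has modulus at most $e^{-c}$. Apply part 1 to the rest of $X_a$.

(3) Use such boxes with $|h|(aR)^{15/8}\asymp1$. By Lemma 3, after centring by its conditional mean, each contributes a factor at least $e^c$. The remaining factor has expectation at least $1$ by Jensen's inequality. ∎

Consequently $P(|X_a|>x)\le Ce^{-cx^{16}}$, and $X_0$ has a bounded continuous density $\rho$.

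## 3. Expansion of spin correlations

The goal of this section is the following proposition.

**Proposition 5.** *Let $\theta\in(0,1)$ and $B>0$. There is $N$ such that the following holds for large $L$. For every $V\subset\mathbb Z^2\cap[-L,L]^2$ of even size $n\le\log^2L$, there is a polynomial $P_V$ of degree at most $N$ with*
$$\big|M^{n/8}\langle\sigma_{MV}\rangle-P_V(M^{-2})\big|\le L^{-B}M^{n/8}\langle\sigma_{MV}\rangle\qquad\text{for all integers }M\ge L^\theta .$$

### 3.1 Discrete holomorphic spinors

In this section we rotate and rescale so that spins sit at the even vertices of the grid $\mathbb Z[i]$ and dual sites at the odd vertices. We identify an edge $c$ of this grid with its midpoint. Let $v(c)$ and $u(c)$ be its even and odd endpoints, and put $\zeta_c=u(c)-v(c)$.

A function $\Psi$ on edges is *discrete holomorphic* if, on the four edges of each unit square, it agrees with a function $z\mapsto\alpha+\beta z$. A *spinor* is a two-valued function that changes sign around prescribed branch points. Contour integrals along the grid are midpoint sums.

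If $F$ and $\Psi$ are discrete holomorphic, then $\oint F\Psi\,dz=0$ around each unit square. This holds because $\sum r=\sum r^2=\sum r^3=0$, where $r$ ranges over $\pm1,\pm i$.

Put $\Psi^*=\overline{\zeta\Psi}$. If $F=F^*$, then $\zeta F\Psi^*=\overline{\zeta F\Psi}$, and so
$$\operatorname{Re}\oint F\Psi^*dz=\operatorname{Re}\oint F\Psi\,dz. \tag{3}$$

Let $n$ be even, let $v_1,\dots,v_n$ be distinct even vertices, and let $u$ be adjacent to $v_1$. The Kadanoff–Ceva observable is
$$F(c)=\zeta_c^{-1/2}\langle\sigma_{v(c)}\mu_{u(c)}\,\mu_u\,\sigma_{v_2}\cdots\sigma_{v_n}\rangle .$$
Here $\mu_{u'}\mu_u$ is the product of $e^{-2\beta_c\sigma_x\sigma_y}=\sqrt2-\sigma_x\sigma_y$ over the bonds crossed by a dual path from $u$ to $u'$.

It is standard that $F=F^*$ is a discrete holomorphic spinor branching at $u,v_2,\dots,v_n$ (see [CIM, §2]). Indeed, the propagation equation on a square has solution space spanned by $\zeta^{\pm1/2}$, and $\bar\zeta_c$ is an affine function of $c$ on that square. At an edge $uv$ we have $|F|=\langle\sigma_v\sigma_{v_2}\cdots\sigma_{v_n}\rangle$.

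In the FK expansion, $|\langle\mu_{u'}\mu_u\sigma_V\rangle|$ is at most the probability that $u,u'$ are dual-connected and every cluster meets $V$ an even number of times. FKG and self-duality bound this by $\tau(u'-u)\langle\sigma_V\rangle$. Griffiths' inequality gives
$$\tau(v-v_1)\langle\sigma_v\sigma_{v_2}\cdots\sigma_{v_n}\rangle\le\langle\sigma_{v_1}\cdots\sigma_{v_n}\rangle .$$
Therefore, with an absolute constant,
$$\|F\|_\infty\le C\langle\sigma_{v_1}\cdots\sigma_{v_n}\rangle,\qquad F(c)\to0\ \text{ as }c\to\infty. \tag{4}$$

For a function $g$ on vertices, let $[g](c)$ be its average over the endpoints of $c$. Define
$$D_\delta g(z)=\frac1{2\delta}\sum_{s=(\pm1\pm i)/2}s\,g(z+\delta s).$$
The function $[g]$ is affine on the square centred at $z$ exactly when $D_1g(z)=0$. Thus, around that square,
$$\Big|\oint F[g]\,dz\Big|\le C\|F\|_\infty|D_1g(z)|. \tag{5}$$
Taylor expansion gives $D_\delta=\bar\partial+\sum_{l\ge1}\delta^{2l}D^{(l)}$, where $D^{(l)}$ is a homogeneous differential operator of order $2l+1$ with constant coefficients.

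### 3.2 Discrete powers

The discrete exponentials
$$E_\lambda(p+iq)=\Big(\frac{1-\lambda}{1+\lambda}\Big)^p\Big(\frac{1-i\lambda}{1+i\lambda}\Big)^q$$
satisfy $D_1E_\lambda=0$. On an edge from $w$ to $w+e$ we have $[E_\lambda]=E_\lambda(w)/(1+\lambda e)$. It follows that $[E_{1/\bar\lambda}]^*=\lambda[E_\lambda]$.

For small $\lambda$, write
$$E_\lambda(z)=\exp\big(-2\lambda z-\tfrac23\lambda^3\bar z-\tfrac25\lambda^5z-\cdots\big)=e^{-2\lambda z}\sum_{k\ge0}P_k(z,\bar z,-2\lambda).$$
Here the polynomial $P_k$ collects the terms whose degree in $\lambda$ exceeds their degree in $z,\bar z$ by $2k$. Define the formal operator
$$T_\delta=\sum_k\delta^{2k}P_k(z,\bar z,\partial),$$
with derivatives acting first. Its $k$-th term lowers homogeneity by $2k$. We have $D_\delta T_\delta\psi=0$ for holomorphic $\psi$, because each coefficient of $D_\delta T_\delta$ is a differential operator that kills all holomorphic exponentials.

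**Lemma 6.** *For $\nu=-\frac12,\frac12,\frac32,\dots$ there is a discrete holomorphic spinor $K_\nu$ branching at $0$ such that*
$$K_\nu\sim[T_1z^\nu]+c_\nu[T_1z^{-1-\nu}]^* \tag{6}$$
*at infinity, to all orders and uniformly in the direction. The constants $c_\nu$ are real, and $c_{-1/2}=1$. On the four edges at $0$ we have $\zeta^{1/2}K_{-1/2}=\pm\sqrt{2\pi}$.*

*Proof.* For $c$ in a closed coordinate quadrant with bisector $e^{i\phi}$, set
$$K_\nu(c)=\frac1{2^\nu\Gamma(-\nu)}\int_0^{e^{-i\phi}\infty}[E_\lambda](c)\,\lambda^{-\nu-1}d\lambda,$$
taking the finite part at $0$. The integral converges at infinity because $[E_\lambda](c)=O(1/\lambda)$.

If $c$ lies on the half-axis with direction $e$, the only pole is $-\bar e$, so the two adjacent quadrants give the same value. Each unit square lies in one closed quadrant. Hence $K_\nu$ is a discrete holomorphic spinor. The values at $0$ follow from $\int_0^\infty t^{-1/2}(1+t)^{-1}dt=\pi$.

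Let $I_\nu$ be the part of the integral with $|\lambda|\le1$. The substitution $\lambda\mapsto1/\bar\lambda$ shows that the other part equals $I_{-1-\nu}^*$. On the segment $|\lambda|\le1$ of the ray, $|E_\lambda(w)|\le e^{-c|\lambda||w|}$ throughout the quadrant. Watson's lemma therefore gives $I_\nu\sim2^\nu\Gamma(-\nu)[T_1z^\nu]$ for every half-integer $\nu$. This proves (6), with $c_\nu=2^{-1-2\nu}\Gamma(1+\nu)/\Gamma(-\nu)$. ∎

Translating $K_\nu$ to an odd vertex reverses $\zeta$, so $c_\nu$ becomes $-c_\nu$ in (6). Accordingly, for a holomorphic spinor $\psi=\sum_{\nu\ge1/2}\psi_\nu z^\nu$ we define
$$U^\pm_\delta\psi=T_\delta\Big(\psi\pm\sum_\nu\delta^{1+2\nu}c_\nu\overline{\psi_\nu}\,z^{-1-\nu}\Big),\qquad S_\delta=T_\delta z^{-1/2}.$$
These are formal series in $\delta^2$, and $D_\delta$ kills them.

### 3.3 Moving one spin

Fix $x_1,\dots,x_n\in\mathbb C$ at mutual distances at least $1$, with $n$ even. Fix offsets $\xi=(\xi_1,\dots,\xi_n,\xi',\xi'')$, each of modulus at most $10$.

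Call a quantity *tame* if it is bounded by $Cn^C$. The constant $C$ may depend on orders of expansion or differentiation and on fixed radii, but not on $n$, $x$, $\xi$ or $\delta$.

**Lemma 7.** *There are tame real numbers $\alpha_k(x,\xi)$, satisfying $\alpha_k(x,-\xi)=(-1)^k\alpha_k(x,\xi)$, with the following property. Suppose that $v_j=x_j/\delta+\xi_j$ and $v'=x_1/\delta+\xi'$ are even vertices, and that $u=x_1/\delta+\xi''$ is a vertex adjacent to $v_1$ and $v'$. Then for every $J$ and $0<\delta\le(C_Jn^{C_J})^{-1}$,*
$$\bigg|\log\frac{\langle\sigma_{v'}\sigma_{v_2}\cdots\sigma_{v_n}\rangle}{\langle\sigma_{v_1}\sigma_{v_2}\cdots\sigma_{v_n}\rangle}-\sum_{1\le k<J}\alpha_k\delta^k\bigg|\le C_Jn^{C_J}\delta^J .$$
*For $n=2$ we have $\alpha_1=\operatorname{Re}\frac{\xi'-\xi_1}{4(x_2-x_1)}$.*

*Proof.* We build a formal solution of $D_\delta g=0$ and then pair it with $F$.

**Step 1: two continuum facts.** Continuum spinors branch at $x_1,\dots,x_n$. Let $d(z)=\min_j|z-x_j|$ and $\Omega_r=\{d>r\}$. For $r<\frac12$ put
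$$\|g\|_{(r)}=\|\nabla g\|_{L^2(\Omega_r)}+\|g\|_{L^2(\Omega_r\setminus\Omega_{1/2})}.$$
Let $\chi_j$ be translates of one smooth cutoff, equal to $1$ on $B(x_j,\frac14)$ and supported in $B(x_j,\frac13)$. Put $\chi=\sum_j\chi_j$.

Let $g$ be a smooth spinor with $g=O(|z|^{-1})$ and $\nabla g=O(|z|^{-2})$ at infinity. Suppose that near each $x_j$ it is holomorphic and equals $b_j(z-x_j)^{-1/2}+O(|z-x_j|^{1/2})$. Then
$$\|g\|_{(r)}\le C_r\big(\|\bar\partial g\|_2+|b|\big), \tag{7}$$
where $|b|$ is the Euclidean norm. To see this, put $g^\circ=g-\sum_j b_j\chi_j(z-x_j)^{-1/2}$. Stokes' formula gives $\|\partial g^\circ\|_2=\|\bar\partial g^\circ\|_2$. Wirtinger's inequality for antiperiodic functions on circles then controls $g^\circ$ on the disjoint discs $B(x_j,\frac12)$.

Next let
$$\mathcal H=\Big\{p(z)\prod_j(z-x_j)^{-1/2}:\ p\text{ a polynomial},\ \deg p<n/2\Big\}.$$
This space has real dimension $n$. It consists of all holomorphic spinors that vanish at infinity and are $O(|z-x_j|^{-1/2})$ at each $x_j$. For $\varphi\in\mathcal H$, let $\varphi_j$ be the coefficient of $(z-x_j)^{-1/2}$.

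The residue theorem gives $\sum_j\varphi_j^2=0$, and hence $\sum_j|\varphi_j|^2=2\sum_j(\operatorname{Re}\varphi_j)^2$. If all $\varphi_j$ vanish, then $\varphi^2$ is entire and so $\varphi=0$. Thus $\varphi\mapsto(\operatorname{Re}\varphi_j)_j$ is an isomorphism from $\mathcal H$ onto $\mathbb R^n$.

**Step 2: the formal solution.** We seek formal series $g=\sum\delta^kg_k$, $\beta_j=\sum\delta^k\beta_{j,k}$ and $\psi_j=\sum\delta^k\psi_{j,k}$. The $g_k$ are smooth spinors that are $O(1/|z|)$ at infinity. The $\beta_{j,k}$ are real. The $\psi_{j,k}$ are holomorphic spinors on $0<|z|<\frac12$ that vanish at $0$. We require $D_\delta g=0$ and
$$\begin{aligned}
g(x_j+z)&=\beta_jS_\delta(z-\delta\xi_j)+(U_\delta^+\psi_j)(z-\delta\xi_j)\qquad(j\ge2),\\
g(x_1+z)&=\beta_1S_\delta(z-\delta\xi_1)-S_\delta(z-\delta\xi')+(U^-_\delta\psi_1)(z-\delta\xi''),
\end{aligned}\tag{8}$$
where the shifts are Taylor expanded in $\delta$.

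We show by induction on $k$ that there is a unique solution, and that $\beta_{j,k}$, $\|g_k\|_{(r)}$ and $\sup_{|z|\le r}|z^{-1/2}\psi_{j,k}|$ are tame for each $r<\frac12$.

The equation reads $\bar\partial g_k=-\sum_{l\ge1}D^{(l)}g_{k-2l}$, which implies $\bar\partial^{k+1}g_k=0$. Interior elliptic estimates therefore extend bounds on $g_k$ to all its derivatives, and also give the decay of its derivatives at infinity.

At order $0$ the solution is $g_0=0$ and $\beta_{1,0}=1$, with all other coefficients zero. At order $k$, condition (8) says that near $x_j$,
$$g_k=\beta_{j,k}(z-x_j)^{-1/2}+\psi_{j,k}(z-x_j)+t_{j,k}.$$
Here $t_{j,k}$ is determined by lower orders. It and its derivatives are tame on compact subsets of the punctured disc. Since $D_\delta$ kills the right sides of (8), we have $\bar\partial t_{j,k}=-\sum_lD^{(l)}g_{k-2l}$. So $\tilde g=g_k-\sum_j\chi_jt_{j,k}$ must solve
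$$\bar\partial\tilde g=\omega:=-(1-\chi)\sum_{l\ge1}D^{(l)}g_{k-2l}-\sum_jt_{j,k}\,\bar\partial\chi_j .$$

The spinor $\omega$ vanishes near each $x_j$, is $O(|z|^{-4})$ at infinity, and has tame $L^2$ norm. With $s(z)=\prod_j(z-x_j)^{(-1)^j/2}$, one solution is $s\cdot\big(\frac1{\pi z}*(\omega/s)\big)$. By Step 1, adding a unique element of $\mathcal H$ makes all the coefficients $b_j=\beta_{j,k}$ real. This gives existence and uniqueness.

For the bounds, choose $\varphi\in\mathcal H$ with $\operatorname{Re}\varphi_j=b_j$. By Stokes' formula,
$$\pi|b|^2=-\operatorname{Re}\int\omega\varphi .$$
In the terms containing $D^{(l)}$, integrate by parts once. The induction hypothesis and (7) bound the right side by $Cn^C\|\varphi\|_{(1/4)}\le Cn^C|b|$. So $|b|$ is tame, and (7) shows that $\|g_k\|_{(r)}$ is tame. The maximum principle then bounds $z^{-1/2}\psi_{j,k}$. This completes the induction.

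Define the $\alpha_k$ by $\log\beta_1=\sum_{k\geq 1}\alpha_k\delta^k$. The formal problem is invariant under $(\delta,\xi)\mapsto(-\delta,-\xi)$, so uniqueness gives the parity statement.

For $n=2$, the spinor $g_1$ is holomorphic, and its singular part at $x_1$ is
$$\alpha_1(z-x_1)^{-1/2}-\tfrac12(\xi'-\xi_1)(z-x_1)^{-3/2}.$$
Multiply $g_1$ by $(x_2-x_1)^{1/2}((z-x_1)(z-x_2))^{-1/2}$. The residue at $x_2$ is real, and the residue at $x_1$ is $\pm i\big(\alpha_1-\frac{\xi'-\xi_1}{4(x_2-x_1)}\big)$. They sum to zero, which gives the formula for $\alpha_1$.

**Step 3: pairing with $F$.** In this step all implicit constants are tame. Let $G=\sum_{k<J}\delta^kg_k$ and $G^\delta(w)=G(\delta w)$.

For $d\le\frac14$, (8) gives $\nabla^lg_k=O(d^{-1/2-k-l})$. For $d\ge\frac14$ and $l\ge1$, interior estimates give $\nabla^lg_k=O(d^{-l})$. Taylor's formula and the formal equation therefore give
$$D_\delta G=O(\delta^{J/2-1})\quad\text{for }c\sqrt\delta\le d\le\tfrac14,\qquad D_\delta G=O(\delta^Jd^{-3})\quad\text{for }d\ge\tfrac14 .$$

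Let $\gamma_j$ be a square grid contour about $v_j$ of radius $\asymp\delta^{-1/2}$. Outside these contours $F[G^\delta]$ is single-valued. Its integral over a large square contour tends to zero, by (4) and $G=O(1/|z|)$. Summing (5) over the unit squares outside the $\gamma_j$ gives
$$\sum_j\oint_{\gamma_j}F[G^\delta]\,dz=O(\delta^{J/2-2})\|F\|_\infty .$$

Let $\hat\beta_j$ and $\sum_{\nu<J}\hat\psi_{j,\nu}z^\nu$ be the truncations of $\beta_j$ and $\psi_j$ to powers of $\delta$ and $z$ below $J$. On $\gamma_j$ the variable $z$ in (8) has size $\asymp\sqrt\delta$, so a term of order $k$ is $O(\delta^{k/2-1/4})$. Hence, up to $O(\delta^{J/2-1})$, the function $G$ equals the right side of (8) with these truncations, with $T_\delta$ truncated, and with the shifts left unexpanded.

By (6) and (3), we may therefore replace $[G^\delta]$ in $\operatorname{Re}\oint_{\gamma_j}F[G^\delta]\,dz$ by
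$$\tfrac12\delta^{-1/2}\hat\beta_jK_{-1/2}(\cdot-v_j)+\sum_{1/2\le\nu<J}\delta^\nu\hat\psi_{j,\nu}K_\nu(\cdot-v_j)$$
for $j\ge2$, and by
$$\tfrac12\delta^{-1/2}\big(\hat\beta_1K_{-1/2}(\cdot-v_1)-K_{-1/2}(\cdot-v')\big)+\sum_{1/2\le\nu<J}\delta^\nu\hat\psi_{1,\nu}K_\nu(\cdot-u)$$
for $j=1$. The error is $O(\delta^{J/2-2})\|F\|_\infty$.

Each kernel that branches at the same vertex as $F$ contributes zero, by the discrete Cauchy theorem. Only the kernels $K_{-1/2}(\cdot-v)$ with $v\in\{v_1,v'\}$ remain.

The product $FK_{-1/2}(\cdot-v)$ is single-valued inside $\gamma_1$ after cutting along the edge $uv$, and it takes opposite values on the two sides of the cut. Its integral is therefore $\pm2\zeta FK_{-1/2}(\cdot-v)$ evaluated at that edge, which equals $\pm2\sqrt{2\pi}\,\langle\sigma_v\sigma_{v_2}\cdots\sigma_{v_n}\rangle$. Using (4), we conclude that
$$\frac{\langle\sigma_{v'}\sigma_{v_2}\cdots\sigma_{v_n}\rangle}{\langle\sigma_{v_1}\sigma_{v_2}\cdots\sigma_{v_n}\rangle}=|\hat\beta_1|+O(\delta^{J/2-2}).$$
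Since $\hat\beta_1=1+O(\delta)$ and $J$ is arbitrary, taking logarithms finishes the proof. ∎

We record a consequence for $n=2$. Let $e$ be a step of the spin lattice. Take $\delta=|x+e/2|^{-1}$, $x_1=\delta(x+e/2)$, $x_2=0$, and offsets $\xi'=-\xi_1=e/2$, $\xi''=ie/2$, $\xi_2=0$. Negating the offsets reverses the step, so the term of order $\delta^2$ cancels. Thus
$$\log\frac{\tau(x+e)}{\tau(x)}=-\frac14\log\frac{|x+e|}{|x|}+O(|x|^{-3}).$$
Summing along paths recovers the classical expansion (compare [AP]):
$$\tau(x)=C_\tau|x|^{-1/4}\big(1+O(|x|^{-2})\big). \tag{9}$$

### 3.4 Proof of Proposition 5

List $V$ as $x=(x_1,\dots,x_n)$. By rounding $sx$ for $0\le s\le1$, we obtain a path of spin-lattice configurations $y^{(i)}$ from $0$ to $x$. It has at most $2nL$ steps, each moving one point to a neighbouring site. Moreover $y^{(i)}=s_ix+O(1)$ with $s_i\in[0,1]$.

Let $M\ge M_0:=\lceil L^{\theta/2}\rceil$. Lemma 7 applies to each step of the path $Mx+y^{(i)}$, with $\delta=1/(M+s_i)$ and with offsets independent of $M$. Let $A_i(\delta)$ be the resulting polynomial of degree less than $J$.

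The path $(M+1)x-y^{(i)}$ runs from $(M+1)x$ back to $Mx$ and has the opposite offsets. Average the two paths and use parity. With $\mu=M+\frac12$,
$$\log\frac{\langle\sigma_{(M+1)V}\rangle}{\langle\sigma_{MV}\rangle}=\frac12\sum_i\bigg[A_i\Big(\frac1{\mu+s_i-\frac12}\Big)-A_i\Big(\frac1{-\mu+s_i-\frac12}\Big)\bigg]+O(L^2M^{-J}).$$
The sum is odd in $\mu$, and its expansion in $1/\mu$ has coefficients $O(L^2)$.

The functions $\log\frac{M+1}M$ and $(M+1)^{-2k}-M^{-2k}$ are also odd in $\mu$, with leading orders $\mu^{-1}$ and $\mu^{-2k-1}$. Matching coefficients successively and summing over $M$ gives
$$\log\langle\sigma_{MV}\rangle=b\log M+q(M^{-2})+O(L^2M^{1-J}),$$
where $q$ is a polynomial of degree at most $J$. Choose $J$ so that the error is $O(L^{-B-1})$ for $M\ge M_0$.

We also have
$$(cL^{-1/8})^n\le M^{n/8}\langle\sigma_{MV}\rangle\le C^n .$$
The lower bound follows from Griffiths' inequality and (F1). The upper bound follows from (F1) by conditioning outside disjoint boxes around the points.

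Letting $M\to\infty$ shows that $b=-n/8$. It follows that $|q(M^{-2})|\le C\log^3L$ for $M\ge M_0$. Interpolating at $M=M_0,2M_0,\dots,(J+1)M_0$ bounds the $k$-th coefficient of $q$ by $CM_0^{2k}\log^3L$. Hence $|q(M^{-2})-q(0)|\le L^{-\theta/2}$ for $M\ge L^\theta$. A Taylor polynomial of $e^{q}$ in powers of $q-q(0)$, of degree depending only on $B$ and $\theta$, gives $P_V$. ∎

## 4. The Laplace transform

We return to $\mathbb Z^2$ and write $\ell=\log(1/a)$ and $h=\operatorname{Re}z$.

**Lemma 8.** *Fix $\theta\in(0,\frac1{10})$ and $A>0$, and put $\gamma=\frac74-5\theta$. There is $N$ with the following property. For small $a$ and $|z|^{16/15}\le A\ell$, some polynomial $P$ of degree at most $N$ satisfies*
$$|Z_{2^{-j}a}(z)-P(4^{-j})|\le a^\gamma Z_{2^{-j}a}(h)\qquad(0\le j\le N+1).$$

*Proof.* **Subsampling.** Let $M\le Ca^{-\theta}$ be a positive integer and put $b=Ma$. Let $s$ be uniform in $[0,b)^2$ and independent of $\sigma$. Define
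$$Y=\sum_{x\in\mathbb Z^2}\lambda_x\,\sigma_{m([s/a]+Mx)},\qquad\lambda_x=a^{-1/8}b^2f(s+bx)=M^{1/8}b^{15/8}f(s+bx).$$
Then $E[Y\mid\sigma]=X_a$.

For fixed $s$, write $\Delta:=Y-X_a=a^{15/8}\sum_yw_y\sigma_{my}$. Let $\bar w$ be the average of $w$ over each block $[s/a]+Mx+\{0,\dots,M-1\}^2$.

The contribution of $\bar w$ is $X_a(\varphi)$ for some $\varphi$ with $|\varphi|\le\operatorname{osc}_{2b}f$. By (1), it is sub-Gaussian with variance parameter $Cb^{7/4}$.

On each block, $w-\bar w$ has sum zero and $\ell^1$ norm $O(M^2)$. Summing by parts along a spanning tree of each block writes its contribution as $a^{15/8}\sum_ej_e(\sigma_{e^+}-\sigma_{e^-})$. Here $|j_e|\le CM^2$, and there are $O(a^{-2})$ edges. Together with (F3), these two bounds give
$$P(|\Delta|>tM^2a^{7/8})\le Ce^{-ct^2}.$$

Since $E[\Delta\mid\sigma]=0$,
$$|Ee^{zY}-Z_a(z)|\le E\big[e^{hX_a}|z\Delta|^2e^{|z\Delta|}\big].$$
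Suppose $|z|^{16/15}\le3A\ell$. The event $|\Delta|\le\ell M^2a^{7/8}$ contributes at most $\ell^CM^4a^{7/4}Z_a(h)$. Its complement contributes at most $a^{-C}e^{-c\ell^2}$, by Cauchy–Schwarz and Lemma 4.

Also $\sum_x\lambda_x^2\le CM^2a^{7/4}$, so
$$\prod_x\big(1+z\lambda_x\sigma_{m([s/a]+Mx)}\big)=e^{zY}\big(1+O(|z|^2M^2a^{7/4})\big).$$
The expectation of the product is
$$\Psi_{b,M}(z)=E_s\sum_{V\subset\mathbb Z^2}M^{|V|/8}\langle\sigma_{MmV}\rangle\prod_{x\in V}\big(zb^{15/8}f(s+bx)\big).$$
For small $a$ we have thus proved
$$|\Psi_{b,M}(z)-Z_a(z)|\le\tfrac12a^\gamma Z_a(h). \tag{10}$$

**Dependence on $M$.** Take $M=\lceil a^{-\theta}\rceil$. The pairs $(2^{-j}a,2^jM)$ all have the same $b$. For any fixed $N$, (10) applies to those with $j\le N+1$ once $a$ is small.

Apply (10) and Lemma 4 to $|f|$ and $2|z|$. They show that the series for $\Psi_{b,2^jM}(2z)$ has absolute sum at most $a^{-C_1}$, where $C_1$ does not depend on $N$. So in $\Psi_{b,2^jM}(z)$, the sets with $|V|>\ell^2$ contribute at most $2^{-\ell^2}a^{-C_1}$.

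Sets of odd size contribute zero. To the remaining sets $mV$ apply Proposition 5, with $L=1/a$ and $B=C_1+2$. This fixes $N$ and gives $\Psi_{b,2^jM}(z)=P(4^{-j})+O(a^2)$. Combine this with (10) and (2). ∎

**Proposition 9.** *For all $\varepsilon,A>0$ and all small $a$,*
$$|Z_a(z)-Z_0(z)|\le a^{7/4-\varepsilon}Z_0(h)\qquad\text{whenever }|z|^{16/15}\le A\ell .$$

*Proof.* Use Lemma 8 with a small $\theta$ and with $A'=2A/\theta$ in place of $A$. Let $a_0$ be small, let $|z|^{16/15}\le A'\log(1/a_0)$, and put $\Lambda=\sup_{a\le a_0}Z_a(h)$. We claim that
$$|Z_a(z)-Z_0(z)|\le C(a/a_0)^\gamma\Lambda\qquad(a\le a_0). \tag{11}$$

Let $u_j=Z_{2^{-j}a_1}(z)$ with $a_1\in(a_0/2,a_0]$, and let $\mathsf T$ be the shift in $j$. The operator $(\mathsf T-1)\prod_{k=1}^N(\mathsf T-4^{-k})$ kills $j\mapsto P(4^{-j})$. By Lemma 8, it therefore maps $u$ to a sequence that is $O(\Lambda2^{-\gamma j})$.

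Suppose $v_0=O(\Lambda)$ and $v_{j+1}-4^{-k}v_j=O(\Lambda2^{-\gamma j})$ with $k\ge1$. Then $v_j=O(\Lambda2^{-\gamma j})$, because $\gamma<2$. Removing the $N$ factors in this way gives $u_{j+1}-u_j=O(\Lambda2^{-\gamma j})$, which proves (11).

It remains to compare $\Lambda$ with $Z_0(h)$. Let $\mathcal A(k,a_0)$ be the assertion that $|\log Z_a-\log Z_0|\le1$ on $[-k,k]$ for all $a\le a_0$. By convergence, $\mathcal A(1,a_0)$ holds for small $a_0$.

Assume $\mathcal A(k,a_0)$. The bound (2) on second derivatives gives $|\log Z_a-\log Z_0|\le C$ on $[-k-1,k+1]$, with $C$ independent of $k$. Then (11) for real $z$ gives $\mathcal A(k+1,c_1a_0)$ for a fixed $c_1>0$, provided $(k+1)^{16/15}\le A'\log(1/a_0)$.

Start from $a_0=a^\theta$ and iterate up to $k=\lceil(A\ell)^{15/16}\rceil$. Since $k=o(\ell)$, we have $c_1^k\ge a^\theta$ for small $a$, so $\mathcal A(k,a^{2\theta})$ holds. Now (11) with $a_0=a^{2\theta}$ gives the bound $Ca^{\gamma(1-2\theta)}Z_0(h)$. Choose $\theta$ small enough. ∎

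## 5. Proof of Theorem 1

Put $x_h=(\log Z_0)'(h)$ and $r_h=Z_0(h)e^{-hx_h}$. The map $h\mapsto x_h$ is continuous, odd and increasing. By Lemma 4 and convexity, $x_h\asymp h^{1/15}$ for large $h$.

To pass from distribution functions to a coupling, we need a lower bound on the density.

**Lemma 10.** *If $|y-x_h|\le1$, then $\rho(y)\ge e^{-C(1+|h|)}r_h$.*

*Proof.* Consider the weak limits, as $R\to\infty$, of the variables $S$ in Lemma 3 with $c\le w_x\le C$ and arbitrary boundary spins. By Lemma 3 and the proof of Lemma 4(2), they belong to the weakly compact set $\mathcal K$ of laws $\mu$ satisfying
$$\int x^2d\mu\le C,\qquad|\hat\mu(t)|\le Ce^{-c|t|^{16/15}}.$$

Each law in $\mathcal K$ has a real-analytic density, which is therefore positive a.e. A convolution of two such laws has an everywhere positive density. By Fourier inversion, that density is jointly continuous in the point and the two laws. So on each compact interval it has a positive lower bound, uniform over $\mathcal K\times\mathcal K$. By Lemma 3, such a bound persists for our limit laws after tilting both by $e^{sx}$ with $|s|\le1$.

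Let $k=\lceil C_0(1+|h|)\rceil$. Place $2k$ non-adjacent boxes in the good square, with $(aR)^{15/8}\to1/k$ as $a\to0$. They fit when $C_0$ is large, since their total macroscopic area is $O(k^{-1/15})$. Write
$$X_a=U+(aR)^{15/8}\sum_{i=1}^{2k}S_i,$$
where $U$ depends only on spins outside the boxes.

Tilt the measure by $e^{hX_a}$. The mean of $X_a$ tends to $x_h$, and its variance is bounded by (2). Given the outside spins, the $S_i$ are independent with tilt parameter $h/k+o(1)$, and so $E|S_i|\le C$. Hence, for small $a$, we have $|U-x_h|\le C_2$ with probability at least $\frac12$, where $C_2$ does not depend on $h$.

Take any sequence of outside configurations with $|U-x_h|\le C_2$. Pass to a subsequence along which $U$ and the $2k$ conditional laws converge. In the limit, each of the $k$ pair sums has density at least $c$ on $[-C_2-2,C_2+2]$. Their average then has density at least $c_2^k$ on $[-C_2-1,C_2+1]$, by comparison with an average of uniform variables centred at the point in question.

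So the limiting tilted law gives every interval $I\subset[x_h-1,x_h+1]$ mass at least $\frac12c_2^k|I|$. Its density is $e^{hy}\rho(y)/Z_0(h)$, which proves the lemma. ∎

Let $\tilde X=X_a+a^{7/4}\mathcal N$, where $\mathcal N$ is an independent standard Gaussian. Write $\tilde\rho$ for its density. Let $\tilde{\mathsf F}$ and $\mathsf F$ be the distribution functions of $\tilde X$ and $X_0$.

Put $H=(A\ell)^{15/16}$. By the tail bound after Lemma 4, we can fix $A$ so that $P(|\tilde X|>x_H)\le a^B$ for small $a$.

For $0\le h\le H$, Fourier inversion gives
$$|\tilde\rho(y)-\rho(y)|\le e^{-hy}\int\big|Z_a(h+it)\,e^{a^{7/2}(h+it)^2/2}-Z_0(h+it)\big|\,dt .$$
Split the integral into three ranges, using a large constant $A''$.

- For $|t|^{16/15}\le A''\ell$, use Proposition 9.
- From there up to $|t|=ca^{-15/8}$, Lemma 4(2) gives a contribution $O(a^2)$.
- Beyond that, the Gaussian factor and Lemma 4 give $O(a^2)$.

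Hence $|\tilde\rho(y)-\rho(y)|\le a^{7/4-2\varepsilon}r_h$ for all $y\ge x_h$.

Integrate this over $[x_h,\ell]$. Both tails beyond $\ell$ are smaller than any power of $a$, while $r_h\ge a^C$. Therefore
$$|\tilde{\mathsf F}(x_h)-\mathsf F(x_h)|\le a^{7/4-3\varepsilon}r_h .$$

Since $H=o(\ell)$, Lemma 10 gives $\rho\ge a^\varepsilon r_h$ on $[x_h-1,x_h+1]$. Using symmetry for negative $x$, we obtain
$$|\mathsf F^{-1}(\tilde{\mathsf F}(x))-x|\le a^{7/4-4\varepsilon}\qquad(|x|\le x_H).$$

Set $X_0=\mathsf F^{-1}(\tilde{\mathsf F}(\tilde X))$. This has the correct law and, after renaming $\varepsilon$, is the required coupling for small $a$. Larger $a$ are covered by increasing $C$.

The $W_p$ bound follows from Cauchy–Schwarz with $B=4p$, since all moments are uniformly bounded. The Kolmogorov bound follows because $\rho$ is bounded. ∎

## 6. Proofs of Theorem 2 and the Corollary

Let $C_\tau$ be the constant of (9) in the original coordinates. Put $k(y)=C_\tau|my|^{-1/4}$ and $Q(f)=\int f\,(k*f)$. Define
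$$\bar k(x)=\int_{[0,1]^2}\int_{[0,1]^2}k(x+y-y')\,dy\,dy',\qquad\kappa_m=\sum_{x\in\mathbb Z^2}\big(\tau(mx)-\bar k(x)\big).$$
By (9) and Taylor's formula, the terms with $x\ne0$ are $O(m^{-1/4}|x|^{-9/4})$. So the series converges absolutely and $\kappa_m=1+O(m^{-1/4})$.

Let $\bar f(y)=f_a([y/a])$. By dominated convergence,
$$EX_a^2-Q(\bar f)=a^{7/4}\sum_x\big(\tau(mx)-\bar k(x)\big)\int\bar f(y)\bar f(y+ax)\,dy=\big(\kappa_m\|f\|_2^2+o(1)\big)a^{7/4}.$$

The function $k*(f+\bar f)$ is uniformly Lipschitz, and $f-\bar f$ has mean zero on each cell. Hence
$$|Q(f)-Q(\bar f)|\le Ca\|f-\bar f\|_1=O(a^{15/8}).$$
It follows that $EX_0^2=Q(f)$, and the variance formula is proved.

For $p\ge2$ we have $W_p(X_a,X_0)\ge\big|\|X_a\|_2-\|X_0\|_2\big|$. When $\kappa_m\neq0$, this is at least $ca^{7/4}$ for small $a$. Together with Theorem 1, this proves Theorem 2. ∎

For the Corollary, take $m=1$. If $f\in C_c^2$, round to the nearest site. Then $f_a(x)=f(ax)+O(a^2)$, so the two sums differ deterministically by $O(a^{15/8})$.

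For the block, round down, and take $f=\mathbf 1_{[0,1)^2}$ and $L=\lfloor1/a\rfloor+1$. Then $M^a=X_{1/L}/\|X_{1/L}\|_2$. Theorem 2 gives $\|X_{1/L}\|_2=\|X_0\|_2+O(a^{7/4})$, and Theorem 1 applies. ∎

## References

[AHL] T. Alcalde López, L. Heeney, M. Lis, *The Ising magnetisation field and the Gaussian free field*, arXiv:2602.05886.

[AP] H. Au-Yang, J. H. H. Perk, *Ising correlations at the critical temperature*, Phys. Lett. A 104 (1984).

[BR] I. Binder, L. Richards, *Power rate of convergence of discrete curves: framework and applications*, arXiv:2407.10243.

[C] F. Camia, *Towards conformal invariance and a geometric representation of the 2D Ising magnetization field*, arXiv:1205.3080.

[CCK] F. Camia, R. Conijn, D. Kiss, *Conformal measure ensembles for percolation and the FK-Ising model*, in Sojourns in Probability Theory and Statistical Physics II, Springer, 2019.

[CGN1] F. Camia, C. Garban, C. M. Newman, *Planar Ising magnetization field I*, Ann. Probab. 43 (2015).

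[CGN2] F. Camia, C. Garban, C. M. Newman, *Planar Ising magnetization field II*, arXiv:1307.3926.

[CGS] P. Cahen, C. Garban, A. Sepúlveda, *The critical Ising magnetization field can be reconstructed from its +/− interfaces*, arXiv:2610.02064.

[CHI] D. Chelkak, C. Hongler, K. Izyurov, *Conformal invariance of spin correlations in the planar Ising model*, Ann. of Math. 181 (2015).

[CIM] D. Chelkak, K. Izyurov, R. Mahfouf, *Universality of spin correlations in the Ising model on isoradial graphs*, arXiv:2104.12858.

[CN] F. Camia, C. M. Newman, *Ising (conformal) fields and cluster area measures*, Proc. Natl. Acad. Sci. USA 106 (2009).

[D] J. Dubédat, *Dimers and families of Cauchy–Riemann operators I*, J. Amer. Math. Soc. 28 (2015).

[DHN] H. Duminil-Copin, C. Hongler, P. Nolin, *Connection probabilities and RSW-type bounds for the FK Ising model*, arXiv:0912.4253.

[DSS] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, arXiv:2107.09243.

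[FM] M. Furlan, J.-C. Mourrat, *A tightness criterion for random fields, with application to the Ising model*, arXiv:1502.07335.

[FSS] J. Fröhlich, B. Simon, T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Comm. Math. Phys. 50 (1976).

[GP] T. M. Garoni, A. Perez, *Berry–Esseen bounds for high-temperature Ising models*, arXiv:2610.25746.

[KAP] X.-P. Kong, H. Au-Yang, J. H. H. Perk, *New results for the susceptibility of the two-dimensional Ising model at criticality*, Phys. Lett. A 116 (1986).
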